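\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\eb{{\mathbf e}}
\def\Fc{{\mathcal F}}
\def\Mc{{\mathcal M}}
\def\Pc{{\mathcal P}}
\def\Qc{{\mathcal Q}}
\def\GB{\mu_{\mathrm{GB}}}
\def\Ehr{\mu_{\mathrm{Ehr}}}
\DeclareMathOperator{\conv}{conv}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title[Gr\"obner bases and integer decomposition]{Gr\"obner bases of polytopes with the integer decomposition property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pc$ be a $d$-dimensional integral convex polytope with the integer decomposition property. Its toric ideal is Cohen--Macaulay and is generated in degrees at most $d+1$. Sturmfels asked whether these two properties pass to a suitably chosen initial ideal. We show that both can fail, and that no polynomial in $d$ can replace the bound $d+1$. For every large $d$ we construct a $d$-dimensional polytope with the integer decomposition property whose toric ideal has, for every monomial order, a Gr\"obner basis element of degree greater than $2^{\sqrt d/15}$.
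\end{abstract}

\maketitle

\section*{Introduction}

The integer decomposition property is the point at which the geometry of an integral convex polytope begins to control the algebra of its toric ring. Cox, Haase, Hibi and Higashitani \cite{CHHH} introduced invariants that measure how far a polytope has to be dilated before it acquires this property. In the present paper we ask how much the property gives once it is there, and we answer this for Gr\"obner bases.

{\bf (0.1)}
An integral convex polytope $\Pc\subset\RR^d$ has the {\em integer decomposition property}, abbreviated (IDP), if for each $k\ge1$ every point of $k\Pc\cap\ZZ^d$ is a sum of $k$ points of $\Pc\cap\ZZ^d$.

Fix a field $\Bbbk$ and let $S=\Bbbk[X_\alpha:\alpha\in\Pc\cap\ZZ^d]$, with all variables of degree one. Two monomials $X^u$ and $X^{u'}$ are in the same {\em fiber} if
\[
\sum_\alpha u_\alpha(\alpha,1)=\sum_\alpha u'_\alpha(\alpha,1).
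\]
The {\em toric ideal} $I_\Pc\subset S$ is generated by the differences of monomials in the same fiber.

{\bf (0.2)}
Suppose that $\Pc$ has dimension $d$ and has (IDP). Then $S/I_\Pc$ is Cohen--Macaulay by Hochster's theorem \cite{Hoc}, and its $h$-vector is the $\delta$-vector of $\Pc$. Its regularity is therefore the largest index $i$ with $\delta_i\ne0$, which is denoted by $\Ehr(\Pc)$ in \cite{CHHH} and is at most $d$. In particular, $I_\Pc$ is generated in degrees at most $d+1$; see also \cite[Chapter 13]{GBCP}.

{\bf (0.3)}
Sturmfels \cite{GBCP,Stu} asked whether these facts are visible on an initial ideal. Following the account in \cite{OT}, his two questions for a $d$-dimensional polytope $\Pc$ with (IDP) are these.
\begin{itemize}
\item[(S1)] Does $I_\Pc$ have a Gr\"obner basis whose elements have degree at most $d+1$?
\item[(S2)] Does $I_\Pc$ have a Cohen--Macaulay initial ideal?
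\end{itemize}
An affirmative answer to (S1) is conjectured in \cite{Stu}.

Both answers are affirmative when $\Pc$ has a regular unimodular triangulation, since $I_\Pc$ then has a squarefree initial ideal defining a ball \cite[Chapter 8]{GBCP}. Many classes of such polytopes are surveyed in \cite{HPPS}. Ohsugi and Hibi \cite{OH} found a polytope with (IDP) that has no regular unimodular triangulation. O'Shea and Thomas \cite{OT} answered (S1) and (S2) affirmatively for the larger class of $\Delta$-normal configurations, those having a regular triangulation in which the subconfiguration in each cell is normal. We know of no earlier counterexample to either question.

\begin{Definition}
For an integral convex polytope $\Pc$, let $\GB(\Pc)$ be the least $k\ge0$ such that, for some monomial order on $S$, the ideal $I_\Pc$ has a Gr\"obner basis whose elements have degree at most $k$.
\end{Definition}

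Our main result, Theorem \ref{main} together with Corollary \ref{alld}, says that for every $d\ge864$ there is a $d$-dimensional polytope $\Pc$ with (IDP) such that
\[
\GB(\Pc)>2^{\sqrt d/15}.
\]
Thus $\GB$ is not bounded by any polynomial in the dimension on polytopes with (IDP). Both (S1) and (S2) have negative answers, over every field (Corollary \ref{CM}). The polytopes are explicit.

The idea is to produce three facets of $\Pc$ whose demands on a monomial order are incompatible. Section 1 gives a general way to fit three Cayley sums with (IDP) into the boundary of one polytope with (IDP). In Section 2 we construct three such Cayley sums whose relations add up to zero. As a consequence, every monomial order orients many relations of one of them in the unfavorable direction. Section 3 shows that such an orientation forces exponentially long steps in a small system of inequalities. Section 4 combines these results.

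The use of a linear dependence among relations to defeat all monomial orders at once goes back to the example of \cite{OH}. The step with Carath\'eodory's theorem in Section 1 is the classical one behind (IDP) for $(d-1)\Pc$; see \cite{BGT,LTZ}. The rounding in Lemma \ref{config} is the usual one for inequalities with a single positive coefficient.

\section{Completing Cayley sums to a polytope with (IDP)}

We say that a tuple $(\Mc_i)$ of integral convex polytopes in $\RR^n$ {\em has} (IDP) if, for all integers $k_i\ge0$, every integer point of $\sum_ik_i\Mc_i$ is a sum consisting of $k_i$ integer points of $\Mc_i$ for each $i$.

Let $n\ge1$, and let $\Mc_0,\Mc_1,\Mc_2,\Mc_3\subset\RR^n$ be integral convex polytopes, each containing the origin. Put
\[
v_0=(0,0,1),\quad v_1=(1,0,0),\quad v_2=(0,1,0),\quad v_3=(-1,-1,0).
\]
Then $v_1+v_2+v_3=0$, and for each $j\in\{1,2,3\}$ the vectors $v_i$ with $i\ne j$ form a basis of $\ZZ^3$. Define $\Qc=n(\Mc_0+\Mc_1+\Mc_2+\Mc_3)$ and
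\begin{equation}\label{defP}
\Pc=\conv\Bigl((\Qc\times\{0\})\cup\bigcup_{i=0}^3(\Mc_i\times\{v_i\})\Bigr)\subset\RR^{n+3}.
\end{equation}
For $j\in\{1,2,3\}$, let $\Fc_j$ be the convex hull of the three polytopes $\Mc_i\times\{v_i\}$ with $i\ne j$.

\begin{Theorem}\label{completion}
With this notation the following hold.
\begin{itemize}
\item[(1)] Each $\Fc_j$ is a face of $\Pc$. Its integer points are the points $(y,v_i)$ with $i\ne j$ and $y\in\Mc_i\cap\ZZ^n$.
\item[(2)] If the triple $(\Mc_i)_{i\ne j}$ has {\em (IDP)} for each $j\in\{1,2,3\}$, then $\Pc$ has {\em (IDP)}.
\end{itemize}
\end{Theorem}

\begin{proof}
(1) The linear form on $\RR^3$ with value $1$ at $v_i$ for all $i\ne j$ has value $-2$ at $v_j$ and $0$ at the origin. Hence $\Fc_j$ is the face of $\Pc$ on which this form is maximal. If $(y,p)\in\Fc_j$ is an integer point, then $p$ is a convex combination of the basis $(v_i)_{i\ne j}$ with integer coefficients. So $p=v_i$ for some $i\ne j$, and then $y\in\Mc_i$.

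(2) Let $(y,p)\in k\Pc\cap\ZZ^{n+3}$. There are real numbers $\lambda_0,\dots,\lambda_3,\kappa\ge0$ with sum $k$ such that
\[
p=\sum_{i=0}^3\lambda_iv_i,\qquad y\in\kappa\Qc+\sum_{i=0}^3\lambda_i\Mc_i.
\]
Since every $\Mc_i$ contains the origin, $\Mc_1+\Mc_2+\Mc_3\subset3\Qc$. We may therefore subtract $\lambda=\min\{\lambda_1,\lambda_2,\lambda_3\}$ from each of $\lambda_1,\lambda_2,\lambda_3$ and add $3\lambda$ to $\kappa$. Now $\lambda_j=0$ for some $j\in\{1,2,3\}$. As $(v_i)_{i\ne j}$ is a basis of $\ZZ^3$, all $\lambda_i$ are integers, and so is $\kappa$.

If $\kappa=0$, the hypothesis gives the required decomposition. Let $\kappa\ge1$. By Carath\'eodory's theorem, for an integer $N\ge n+1$ every point of $N\Mc_i$ is the sum of a vertex of $\Mc_i$ and a point of $(N-1)\Mc_i$. We apply this repeatedly to each summand of
\[
y\in\sum_{i=0}^3(\lambda_i+\kappa n)\Mc_i.
\]
This writes $y$ as the sum of $\lambda_i+(\kappa-1)n$ vertices of $\Mc_i$ for each $i$ and one further point $y'\in\Qc$, which is necessarily an integer point. Taking $n$ vertices of each $\Mc_i$ at a time, we form $\kappa-1$ more integer points of $\Qc$. Thus $(y,p)$ is the sum of $\kappa$ integer points of $\Qc\times\{0\}$ and $\lambda_i$ integer points of $\Mc_i\times\{v_i\}$ for each $i$, as required.
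\end{proof}

\section{Three facets whose relations add up to zero}

In this section we choose the polytopes $\Mc_i$. Fix an integer $m\ge2$, and let $\eb_1,\dots,\eb_m$ be the unit vectors of $\ZZ^m$. The index $j\in\{1,2,3\}$ is read modulo $3$.

We define a set $T=T_0\cup T_1\cup T_2\cup T_3$ of triples $t=(t^1,t^2,t^3)$ of vectors in $\ZZ^m$.
\begin{itemize}
\item $T_0$ consists of the three cyclic shifts of each of the triples
\[
(\eb_g-2\eb_h,\ \eb_h-\eb_g,\ \eb_h)\quad\text{and}\quad(-\eb_g-\eb_h,\ \eb_g,\ \eb_h),
\]
where $(g,h)$ runs over the ordered pairs with $g\ne h$.
\item For $j\in\{1,2,3\}$, the set $T_j$ consists of the $2m$ triples with
\[
t^j=0,\qquad t^{j+1}=\pm\eb_h,\qquad t^{j+2}=-t^{j+1}.
\]
\end{itemize}
These triples are distinct, so $|T|=6m(m-1)+6m=6m^2$. The following properties are immediate.
\begin{itemize}
\item[(T1)] $t^1+t^2+t^3=0$ for every $t\in T$.
\item[(T2)] The positive entries of each vector $t^j$ add up to at most $1$.
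\item[(T3)] $\sum_{t\in T_i}t^j=0$ for all $i$ and $j$.
\end{itemize}

Define linear maps $\varphi_j\colon\RR^m\to\RR^T$ by $\varphi_j(x)_t=\langle t^j,x\rangle$. They are injective, and (T1) says that
\begin{equation}\label{sumzero}
\varphi_1+\varphi_2+\varphi_3=0.
\end{equation}
Let
\[
L=\varphi_1(\ZZ^m)+\varphi_2(\ZZ^m)+\varphi_3(\ZZ^m)\subset\ZZ^T,\qquad \Lambda=\ZZ^T/L,
\]
and let $a_t\in\Lambda$ be the class of the unit vector indexed by $t$. By (T3) there is a surjective homomorphism $\deg\colon\Lambda\to\ZZ^4$ which, for $i=0,\dots,3$, sends each $a_t$ with $t\in T_i$ to the unit vector indexed by $i$.

\begin{Lemma}\label{config}
Let $j\in\{1,2,3\}$.
\begin{itemize}
\item[(1)] The group $\Lambda$ is free of rank $6m^2-2m$, and the $a_t$ are distinct.
\item[(2)] The elements of $L$ that vanish on $T_j$ are exactly those of $\varphi_j(\ZZ^m)$.
\item[(3)] If $z\in\Lambda$ is a nonnegative real combination of the $a_t$ with $t\notin T_j$, then it is a nonnegative integer combination of them.
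\end{itemize}
\end{Lemma}

\begin{proof}
Consider a vector $v=\varphi_1(x^1)+\varphi_2(x^2)+\varphi_3(x^3)$ in the real span of $L$. Its coordinates on $T_j$ are the entries of $\pm(x^{j+1}-x^{j+2})$. By \eqref{sumzero},
\begin{equation}\label{normalform}
v=\varphi_j(x^j-x^{j+2})+\varphi_{j+1}(x^{j+1}-x^{j+2}).
\end{equation}
This proves (2). It also shows that $L$ has rank $2m$ and contains every integer vector of its real span. Hence $\Lambda$ is free of the stated rank.

If $v\ne0$, then at least two of the three differences $x^{j+1}-x^{j+2}$ are nonzero, so $v$ is not supported on a single $T_i$. On the other hand, $a_t=a_{t'}$ implies that $t$ and $t'$ lie in the same $T_i$, by comparing degrees. Hence the $a_t$ are distinct, which proves (1).

For (3), write $z=\sum_tr_ta_t$ with $r\in\RR_{\ge0}^T$ vanishing on $T_j$, and also $z=\sum_tu_ta_t$ with $u\in\ZZ^T$. Then $v=r-u$ lies in the real span of $L$ and is integral on $T_j$. So the second term in \eqref{normalform} belongs to $L$. Adding it to $u$, we may assume that $r=u+\varphi_j(x)$ for some $x\in\RR^m$.

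Put $r'=u+\varphi_j(\lfloor x\rfloor)$, where $x$ is rounded down coordinatewise. This is an integer vector that represents $z$ and vanishes on $T_j$. By (T2),
\[
r'_t=r_t-\langle t^j,x-\lfloor x\rfloor\rangle>r_t-1\ge-1
\]
for every $t$. Hence $r'\ge0$.
\end{proof}

Identify the kernel of $\deg$ with $\ZZ^n$, where $n=6m^2-2m-4$. Choose an element $t_i\in T_i$ for each $i$, and set
\[
\Mc_i=\conv\{a_t-a_{t_i}:t\in T_i\}\subset\RR^n.
\]
Let $\Pc_m$ be the polytope \eqref{defP} built from these four polytopes. For $t\in T_i$ we write $\alpha_t=(a_t-a_{t_i},v_i)$, and we write $X_t$ for the variable of $S$ belonging to $\alpha_t$. In this way each $u\in\ZZ_{\ge0}^T$ gives a monomial $X^u$.

\begin{Proposition}\label{polytope}
The polytope $\Pc_m$ has dimension $6m^2-2m-1$ and has {\em (IDP)}. If $u\in\ZZ^T_{\ge0}$ vanishes on $T_j$, where $j\in\{1,2,3\}$, then the fiber of $X^u$ consists exactly of the monomials $X^{u+\varphi_j(x)}$ with $x\in\ZZ^m$ and $u+\varphi_j(x)\ge0$.
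\end{Proposition}

\begin{proof}
The vectors $a_t-a_{t_i}$ generate $\ZZ^n$. Hence $\Qc$ has dimension $n$ and $\Pc_m$ has dimension $n+3$.

Let $y$ be an integer point of $\sum_{i\ne j}k_i\Mc_i$. By Lemma \ref{config}(3), the element $y+\sum_{i\ne j}k_ia_{t_i}$ is a sum of vectors $a_t$ with $t\notin T_j$. Comparing degrees, exactly $k_i$ of the summands have $t\in T_i$. Thus $(\Mc_i)_{i\ne j}$ has (IDP), and the integer points of $\Mc_i$ are the $a_t-a_{t_i}$ with $t\in T_i$. By Theorem \ref{completion}, $\Pc_m$ has (IDP), and the integer points of the face $\Fc_j$ are the $\alpha_t$ with $t\notin T_j$.

Since $\Fc_j$ is a face, every monomial in the fiber of $X^u$ is of the form $X^{u'}$ with $u'\in\ZZ_{\ge0}^T$ vanishing on $T_j$. The vectors $v_i$ with $i\ne j$ are linearly independent, so such a monomial lies in the fiber if and only if $\sum_tu'_ta_t=\sum_tu_ta_t$. Now apply Lemma \ref{config}(2).
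\end{proof}

\section{Systems whose improving solutions are long}

We call a linear inequality in $x\in\RR^m$ {\em basic} if it has one of the forms
\[
x_h\ge0,\qquad -x_h\ge0,\qquad x_g-2x_h\ge0,\qquad -x_g-x_h\ge0,
\]
where $g\ne h$. For each $j$, every basic inequality can be written as $\langle t^j,x\rangle\ge0$ with some $t\in T\setminus T_j$.

\begin{Theorem}\label{long}
Let $s\ge1$, and let $\gamma\in\RR^m$ have at least $2s+2$ positive entries. Then there is a system of basic inequalities with the following properties.
\begin{itemize}
\item[(1)] Some nonzero $x^*\in\ZZ^m$ satisfies all of them with equality.
\item[(2)] Every solution $x\in\ZZ^m$ with $\langle\gamma,x\rangle>0$ has a coordinate smaller than $-2^{s-1}$.
\end{itemize}
\end{Theorem}

\begin{proof}
{\bf (First Step)}
We arrange $2s+2$ indices with positive entries into ordered pairs $(g_i,h_i)$, $0\le i\le s$, and write $p_i=\gamma_{g_i}$ and $q_i=\gamma_{h_i}$.

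The pair $(g_0,h_0)$ carries the two largest of these entries. Put $W=\min\{p_0,q_0\}$. Group the other $2s$ indices into pairs arbitrarily, and number these pairs so that the differences $\delta_i=|p_i-q_i|$ satisfy
\[
W>\delta_1\ge\delta_2\ge\dots\ge\delta_s\ge0.
\]
We are still free to choose the order inside each pair, that is, the sign of $p_i-q_i$. We do this for $i=s,s-1,\dots,1$ in turn so that
\[
R_i=\sum_{k=i}^s2^k(p_k-q_k)\quad\text{satisfies}\quad|R_i|\le2^i\delta_i.
\]
For $i=s$ either choice works. If the bound holds for $i+1$, then $|R_{i+1}|\le2\cdot2^i\delta_i$. Giving $p_i-q_i$ the sign opposite to that of $R_{i+1}$, we get
\[
|R_i|=\bigl||R_{i+1}|-2^i\delta_i\bigr|\le2^i\delta_i.
\]
In particular,
\begin{equation}\label{balance}
|R_1|<2W.
\end{equation}

\noindent
{\bf (Second Step)}
Write $\xi_i=x_{g_i}$ and $\eta_i=x_{h_i}$. The system consists of
\[
\xi_{i+1}\ge2\xi_i,\quad\eta_{i+1}\ge2\eta_i\quad(0\le i<s),\qquad\xi_s+\eta_s\le0,
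\]
together with $x_h\ge0$ and $-x_h\ge0$ for every index $h$ outside the pairs. The vector $x^*$ with $\xi_i=2^i$, $\eta_i=-2^i$ and all other coordinates zero proves (1).

\noindent
{\bf (Third Step)}
Let $x$ be an integer solution and put $r=\xi_s$. Then
\begin{equation}\label{chain}
\xi_i\le2^{i-s}r,\qquad\eta_i\le-2^{i-s}r\qquad(0\le i\le s).
\end{equation}
If $r=0$, then all coordinates of $x$ are nonpositive and $\langle\gamma,x\rangle\le0$.

Suppose that $0<|r|\le2^{s-1}$. By \eqref{balance} and \eqref{chain},
\[
\sum_{i=1}^s(p_i\xi_i+q_i\eta_i)\le2^{-s}rR_1<W.
\]
For $i=0$, the two upper bounds in \eqref{chain} lie in $[-1/2,1/2]$ and one of them is negative. As $\xi_0$ and $\eta_0$ are integers, both are at most $0$ and one is at most $-1$. Hence $p_0\xi_0+q_0\eta_0\le-W$, and so $\langle\gamma,x\rangle<0$.

Consequently $\langle\gamma,x\rangle>0$ forces $|r|>2^{s-1}$. Since $\xi_s=r$ and $\eta_s\le-r$, one of these two coordinates is then smaller than $-2^{s-1}$. This proves (2).
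\end{proof}

\section{Gr\"obner bases of large degree}

We can now prove the main result.

\begin{Theorem}\label{main}
Let $s\ge1$ and $m=6s+6$. Then $\Pc_m$ is a polytope of dimension $6m^2-2m-1$ with {\em (IDP)}, and
\[
\GB(\Pc_m)>(3m-1)\,2^{s-1}.
\]
\end{Theorem}

\begin{proof}
The first assertion is part of Proposition \ref{polytope}. Fix a monomial order on $S$, and let $J$ be the initial ideal of $I_{\Pc_m}$. It suffices to find a minimal monomial generator of $J$ whose degree exceeds $(3m-1)2^{s-1}$.

\noindent
{\bf (First Step)}
The reduced Gr\"obner basis of $I_{\Pc_m}$ consists of finitely many binomials. There is a real weight vector $w$ on the variables for which the initial monomial of each of them is strictly heavier than its other monomial \cite[Chapter 1]{GBCP}. This condition is open, so we may take the coordinates of $w$ to be linearly independent over $\QQ$.

Reduction by the Gr\"obner basis lowers the weight at each step and ends at the unique monomial of the fiber that is not in $J$. Therefore
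\begin{itemize}
\item[($*$)] a monomial lies in $J$ if and only if its fiber contains a monomial of smaller weight.
\end{itemize}

\noindent
{\bf (Second Step)}
Restrict $w$ to the variables $X_t$, $t\in T$, and define $\gamma^1,\gamma^2,\gamma^3\in\RR^m$ by
\[
\langle\gamma^j,x\rangle=-\langle w,\varphi_j(x)\rangle.
\]
Since $\varphi_j$ is injective, the choice of $w$ gives $\langle\gamma^j,x\rangle\ne0$ for every nonzero $x\in\ZZ^m$. In particular no entry of $\gamma^j$ vanishes.

By \eqref{sumzero} we have $\gamma^1+\gamma^2+\gamma^3=0$. So for each $h$ at least one of $\gamma^1_h,\gamma^2_h,\gamma^3_h$ is positive. Hence there is a $j$ for which $\gamma=\gamma^j$ has at least $m/3=2s+2$ positive entries. We fix this $j$.

\noindent
{\bf (Third Step)}
Apply Theorem \ref{long} to $\gamma$. Choose $Z\subset T\setminus T_j$ so that the resulting system reads
\[
\varphi_j(x)_t\ge0\qquad(t\in Z).
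\]
The vector $x^*$ satisfies $\varphi_j(x^*)_t=0$ for $t\in Z\cup T_j$. Replacing $x^*$ by $-x^*$ if necessary, we may assume that $\langle\gamma,x^*\rangle>0$.

Define $u\in\ZZ_{\ge0}^T$ by $u_t=|\varphi_j(x^*)_t|$. Then $u$ vanishes on $Z\cup T_j$, and $u+\varphi_j(x^*)\ge0$. By Proposition \ref{polytope}, the monomial $X^{u+\varphi_j(x^*)}$ is in the fiber of $X^u$, and it has smaller weight. Thus $X^u\in J$ by ($*$).

\noindent
{\bf (Fourth Step)}
Let $X^{u'}$ be a minimal generator of $J$ dividing $X^u$. Then $u'$ also vanishes on $Z\cup T_j$. By ($*$) and Proposition \ref{polytope}, there is an $x\in\ZZ^m$ with
\[
u'+\varphi_j(x)\ge0\qquad\text{and}\qquad\langle\gamma,x\rangle>0.
\]
The coordinates in $Z$ show that $x$ solves the system. By Theorem \ref{long}(2), $x_h<-2^{s-1}$ for some $h$. For every $t\in T$ with $t^j=\eb_h$ it follows that
\[
u'_t\ge-x_h>2^{s-1}.
\]
There are $3(m-1)$ such triples in $T_0$, and one in each of $T_{j+1}$ and $T_{j+2}$. Hence $X^{u'}$ has degree greater than $(3m-1)2^{s-1}$, as desired.
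\end{proof}

\begin{Corollary}\label{alld}
For every $d\ge864$ there is a $d$-dimensional integral convex polytope $\Pc$ with {\em (IDP)} and $\GB(\Pc)>2^{\sqrt d/15}$.
\end{Corollary}

\begin{proof}
Let $s=\lfloor\sqrt{d/216}\rfloor-1\ge1$ and $m=6s+6$. Then $\dim\Pc_m<216(s+1)^2\le d$. Passing to a lattice pyramid of height one raises the dimension by one, preserves (IDP), and only adds a variable that does not occur in the generators of the toric ideal. So we obtain a $d$-dimensional polytope $\Pc$ with (IDP) and
\[
\GB(\Pc)=\GB(\Pc_m)>8\cdot2^{s-1}=2^{s+2}>2^{\sqrt{d/216}}>2^{\sqrt d/15}.\qedhere
\]
\end{proof}

\begin{Corollary}\label{CM}
Questions {\em (S1)} and {\em (S2)} both have negative answers in dimension $17387$ and in all sufficiently large dimensions.
\end{Corollary}

\begin{proof}
For $s=8$ we have $m=54$, $\dim\Pc_m=17387$ and $\GB(\Pc_m)>161\cdot128=20608$. For large $d$ use Corollary \ref{alld}. This settles (S1).

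Suppose that a $d$-dimensional polytope $\Pc$ with (IDP) has an initial ideal $J$ with $S/J$ Cohen--Macaulay. The rings $S/J$ and $S/I_\Pc$ have the same Hilbert series. The regularity of a Cohen--Macaulay standard graded algebra is the degree of its $h$-polynomial, so $S/J$ has regularity $\Ehr(\Pc)\le d$. Hence $J$ is generated in degrees at most $d+1$. Thus every counterexample to (S1) is also a counterexample to (S2).
\end{proof}

\begin{Remark}
Taken alone, each face $\Fc_j$ has a toric ideal with a squarefree initial ideal. Indeed, choose a generic $w$ for which all entries of $\gamma^j$ are negative. Suppose that $u+\varphi_j(x)\ge0$ and $\langle\gamma^j,x\rangle>0$. Define $x'$ by $x'_h=-1$ if $x_h<0$ and $x'_h=0$ otherwise, so that $\langle\gamma^j,x'\rangle>0$. By (T2), a negative coordinate $\varphi_j(x')_t$ equals $-1$, and in that case $\varphi_j(x)_t\le-1$ as well, whence $u_t\ge1$. So $X^u$ is divisible by a squarefree monomial of the initial ideal. The large degrees in Theorem \ref{main} arise because \eqref{sumzero} prevents any one weight from suiting all three faces.
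\end{Remark}

We have not tried to minimize the dimension of a counterexample, and we prove no upper bound for $\GB$. The following questions remain.

\begin{Question}
Let $\Pc$ be a $d$-dimensional integral convex polytope with {\em (IDP)}.
\begin{itemize}
\item[(1)] Is $\GB(\Pc)$ bounded by some function of $d$?
\item[(2)] Does $\GB(\Pc)\le d+1$ hold when $\Pc$ is smooth?
\item[(3)] Is there an integer $k$, independent of $\Pc$ and $d$, such that $\GB(k\Pc)\le d+1$?
\end{itemize}
\end{Question}

\end{document}
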